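\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Leb}{\mathrm{Leb}}
\renewcommand{\Re}{\mathrm{Re}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The order of magnitude of all moments of the Riemann zeta function on typical short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
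For $t$ chosen at random in $[T,2T]$, we determine
\[
\int_{-H}^{H}|\zeta(\tfrac12+\ii t+\ii h)|^\beta\,\rd h
\]
up to a factor that is bounded above and below in probability. The result is uniform for $\beta$ in compact subsets of $(0,\infty)$ and for all $H$ between a large multiple of $1/\log T$ and $T$. For $H=\log^\theta T$, it removes the factor $(\log T)^{o(1)}$ from the theorem of Arguin, Ouimet and Radziwi\l\l, and gives the exact power of $\log\log T$ below, at and above the freezing point. It also describes the critical window around that point, and the passage from bounded to long intervals. All lower bounds are unconditional. For fixed $\theta$ and $\beta$, the upper bound uses the Riemann hypothesis only if both $\theta\ge3$ and $\beta>4$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Moments over large intervals}

Let $\tau$ be uniformly distributed on $[T,2T]$, and write $L=\log T$. According to \citet{KS}, one should have $\E|\zeta(\frac12+\ii\tau)|^\beta\sim C_\beta L^{\beta^2/4}$ for each $\beta>0$. This is known only for $\beta=2$ and $\beta=4$. The order of magnitude is much better understood. The lower bound $\gg L^{\beta^2/4}$ holds for all $\beta>0$ \citep{RS,HS}. The matching upper bound holds for $\beta\le4$ \citep{HRS}, and for all $\beta$ on the Riemann hypothesis (RH) by \citet{Ha13}, who refined \citet{So}. Our aim is to reach the same precision on a typical interval of any length.

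\subsection{Moments over short intervals}

Put
\[
\cZ_\beta(H)=\int_{-H}^H|\zeta(\tfrac12+\ii\tau+\ii h)|^\beta\,\rd h,
\qquad
\cE_H=\prod_{\log p\le 1/H}|1-p^{-1/2-\ii\tau}|^{-1}.
\]
\citet{FHK} and \citet{FK} predicted that $\cZ_\beta(H)$ \emph{freezes}: beyond a critical value of $\beta$, it is governed by the few highest peaks in the interval. \citet{AOR} confirmed this. They proved that $\cZ_\beta(L^\theta)=L^{f_\theta(\beta)+o(1)}$ with probability $1-o(1)$, for fixed $\theta>-1$ and $\beta>0$, assuming RH for the upper bound if $\theta>3$. The critical value $\beta_c$ and the exponent $f_\theta$ are given in the following table, along with a second exponent $g_\theta$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|ccc}
 & & \beta<\beta_c & \beta=\beta_c & \beta>\beta_c\\ \hline
-1<\theta\le0 & f_\theta(\beta) & \frac{\beta^2}4(1+\theta)+\theta & 1+2\theta & \beta(1+\theta)-1\\
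\beta_c=2 & g_\theta(\beta) & 0 & 1/2 & 3\beta/4\\ \hline
\theta>0 & f_\theta(\beta) & \frac{\beta^2}4+\theta & 1+2\theta & \beta\sqrt{1+\theta}-1\\
\beta_c=2\sqrt{1+\theta} & g_\theta(\beta) & 0&0& \beta/(4\sqrt{1+\theta})
\end{array}
\]

Several upper bounds have since been sharpened. \citet{Ha19} obtained the factor $(\log L)^{-1/2}$ for $\theta=0$ and $\beta=2$. \citet{AH} extended his bound to $\theta<0$, where the factor $\cE_H$ appears. For $\theta>0$ and $\beta>\beta_c$, the upper bound with exponent $g_\theta$ is due to \citet{AB} if $\theta<3$, and to \citet{ABRo} for all $\theta$ on RH. For the maximum, \citet{ABR1,ABR2} proved tightness at $\theta=0$. We obtain matching bounds in every entry of the table.

\begin{theorem}[Moments]\label{thm:fixed}
Fix $\theta>-1$ and $\beta>0$, and let $H=L^\theta$. As $T\to\infty$, the ratio
\[
\frac{\cZ_\beta(H)}{\cE_H^\beta\,(\log T)^{f_\theta(\beta)}(\log\log T)^{-g_\theta(\beta)}}
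\]
is bounded away from $0$ in probability. It is bounded above in probability if $\theta<3$, or if $\beta\le4$, or if RH holds.
\end{theorem}

For $\theta\ge0$ we have $\cE_H\asymp1$. For $\theta<0$ this factor cannot be dropped, because $\log\cE_H$ is asymptotically Gaussian with variance $\frac12|\theta|\log L$.

The exponent $g_\theta(\beta)$ jumps at $\beta=\beta_c$ and at $\theta=0$. Our main result is a single formula that resolves both jumps. Define
\begin{equation}\label{eq:param}
\begin{gathered}
a=\log(H\vee1),\qquad N=\log\big((H\wedge1)L\big),\qquad m=\sqrt{1+a/N},\\
\lambda=\frac1{2m}\log\frac{N^{3/2}}{1+a},\qquad M=mN-\lambda,\qquad
\ell=\frac1{|\beta-2m|+N^{-1/2}},
\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:Psi}
\Psi_\beta(H)=
\begin{cases}
H e^{\beta^2N/4}\min\{1,(1+a)/\ell\}, &\text{if }\beta\le2m,\\[1mm]
L^{-1}e^{\beta M}\,\ell\,\min\{\ell,N/(1+a)\}, &\text{if }\beta>2m.
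\end{cases}
\end{equation}

\begin{theorem}[Moments, uniform version]\label{thm:main}
Given $A\ge2$ and $\e>0$, there is $C=C(A,\e)$ such that, for all $T\ge C$, $C/L\le H\le T$ and $1/A\le\beta\le A$,
\begin{equation}\label{eq:mainlow}
\P\big(\cZ_\beta(H)<C^{-1}\cE_H^\beta\Psi_\beta(H)\big)\le\e.
\end{equation}
If in addition $\beta\le4-1/A$, or $H\le L^{3-1/A}$, or RH holds, then
\begin{equation}\label{eq:mainup}
\P\big(\cZ_\beta(H)>C\,\cE_H^\beta\Psi_\beta(H)\big)\le\e.
\end{equation}
\end{theorem}

\begin{proof}
See Section~\ref{sec:up} for \eqref{eq:mainup} and Section~\ref{sec:low} for \eqref{eq:mainlow}.
\end{proof}

Theorem~\ref{thm:fixed} follows by taking $H=L^\theta$. The only exception is the upper bound for $\beta=4$ and $\theta\ge3$, which follows from the classical fourth moment and Markov's inequality. As an example inside the critical window, take $H=1$ and $\beta=2+(\log L)^{-\alpha}$ with $0<\alpha\le\frac12$. Then $\cZ_\beta(1)$ has order $L^{\beta-1}(\log L)^{2\alpha-3/2}$.

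The proof also locates the maximum, which is needed in the frozen phase.

\begin{theorem}[Local maximum]\label{thm:max}
Given $A\ge2$ and $\e>0$, there is $C$ such that, for $T\ge C$ and $C/L\le H\le L^A$, the quantity
\[
\max_{|h|\le H}\log|\zeta(\tfrac12+\ii\tau+\ii h)|-\log\cE_H-M
\]
is less than $-C$ with probability at most $\e$. If $H\le L^{3-1/A}$ or RH holds, it exceeds $C$ with probability at most $\e$.
\end{theorem}

This contains Conjecture~1.3 of \citet{AOR}, on RH when $\theta\ge3$.

Two problems are left open. We do not remove RH when $\theta\ge3$ and $\beta>4$, where the fourth moment no longer suffices for our argument. We also do not obtain limit laws. Slightly to the right of the critical line, and for $\theta>0$, limit laws for the Gibbs measure and the maximum were found by \citet{Ou1,Ou2}.

\subsection{Relations to other models}

For $H\le1$, formula \eqref{eq:Psi} has the same shape as the partition function of a branching random walk with $N$ generations. See \citet{AS} for the critical case, \citet{Ma} for the frozen phase, and \citet{Pa} for the critical window. For $H>1$, the model is a forest of $e^a$ such walks. The dependence of $M$ on $a$ agrees with what \citet{ADH} found in a Gaussian model and conjectured for $\zeta$.

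\medskip\noindent\textbf{Notation.}
We write $x\wedge y$ and $x\vee y$ for the minimum and maximum. Implied constants, and the positive constants $c,C$, may depend on $A$. Any other dependence is shown by a subscript. The symbols $\P,\E$ refer to $\tau$. The symbols $\bP,\bE$ refer to the model in which the numbers $p^{-\ii t}$ are replaced by independent uniform points of the unit circle. Finally, $\gamma$ is the law of a vector of independent $\mathcal N(0,\frac12)$ variables, in any dimension.

\subsection{Outline of the proof}

After the factor $\cE_H$ is removed, the logarithm of the Euler product behaves like a Gaussian walk with $N$ steps. Throughout the interval, these walks stay essentially below a straight line that starts at height $\asymp a$ and ends at height $M$. By the ballot theorem, a walk does so and ends near $M-y$ with probability about
\begin{equation}\label{eq:Pi}
\Pi(y)=N^{-1/2}e^{-(M-y)^2/N}\min\Big\{1,\frac{(1+a)(1+y)}N\Big\}.
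\end{equation}
Lemma~\ref{lem:Psi} shows that $\Psi_\beta(H)\asymp H\sum_{y\ge0}e^{\beta(M-y)}\Pi(y)$. We must therefore control every level $y$ with the same constants.

For the upper bound, we stop the walk at the first block of primes that behaves badly, as in \citet{Ha13} and \citet{HRS}. We compare the stopped walk with a Gaussian one through polynomial majorants and the twisted fourth moment, following \citet{ABR1}. A similar scheme on RH appears in \citet{ABRo}. The barrier method goes back to \citet{Br}.

For the lower bound, we stay on the critical line and use no information on zeros. The quotient of $\zeta$ by its Euler product up to $X$ has no Dirichlet coefficients in $(1,X]$. Hence a suitable average of it on the scale $1/\log X$ equals $1$. This idea is in the spirit of \citet{Ra}. Combined with the maximal function of \citet{Pe}, it bounds every moment of $\zeta$ below by that of the Euler product at its regular points. We then apply the second moment method at each level $y$. As in \citet{Ki} and \citet{ABR2}, the first and last scales are discarded to make the variance small.

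\section{Upper bounds}

Fix $A\ge2$. Put $b=4-1/(4A)$, or $b=2A+2$ when RH is assumed. Except in the last paragraphs of Sections~\ref{sec:up} and~\ref{sec:low}, we suppose that $H\le L^{A^2}$ and that $HL$ is large. The notation $o(1)$ refers to $HL\to\infty$ and is uniform. Thus $a\ll N$, $1\le m\ll1$ and $0\le\lambda\le\frac34\log N$.

\subsection{Moment estimates}

Let $r_0$ be a large integer depending only on $A$, and set
\[
n=\lfloor\log L\rfloor,\quad k_0=\lfloor\log(1\vee H^{-1})\rfloor,\quad \Delta_j=n-j,\quad d_j=j\wedge\Delta_j,\quad \log\log X_j=j+e^{-j/10}.
\]
Then $He^{k_0}\asymp e^a$ and $n-k_0=N+O(1)$. For $1\le j\le n-r_0$, let $\mathcal P_j$ be the set of primes in $(X_{j-1},X_j]$. The prime number theorem gives
\begin{equation}\label{eq:pnt}
\sum_{p\in\mathcal P_j}\frac1p=1-(e^{1/10}-1)e^{-j/10}+O\big(\exp(-ce^{j/2})\big).
\end{equation}
The small deficit from $1$ will let $\gamma$ dominate far into the tails. Define
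\[
Y_j(t)=\Re\sum_{p\in\mathcal P_j}\big(p^{-1/2-\ii t}+\tfrac12p^{-1-2\ii t}\big),\qquad S_k=\sum_{1\le j\le k}Y_j.
\]
Then $\prod_{p\le X_k}|1-p^{-1/2-\ii t}|^{-1}\asymp e^{S_k(t)}$. We write $Y_j^\alpha$ for $Y_j$ with $\ii t$ replaced by $\alpha+\ii t$.

A \emph{polynomial} is a finite sum $F(t)=\sum c_{\mu,\nu}(\mu/\nu)^{-\ii t}$ over coprime positive integers. Let $\|F\|$ be the maximum of $\sum|c_{\mu,\nu}|$ and of all the $\mu,\nu$ that occur. This quantity is submultiplicative. We call $F$ \emph{short} if $\|F\|\le T^{1/100}$. Integrating term by term gives
\begin{equation}\label{eq:mv}
\E F(\tau+h)=\bE F+O(T^{-1/2})\qquad\text{for $F$ short and }h\in\R.
\end{equation}
Let $W=\Re\sum_p(a_pp^{-\ii t}+a'_pp^{-2\ii t})$ and $\Sigma\ge\sum_p(|a_p|+|a'_p|)^2$. H\"older's inequality and the Bessel function bound $I_0(x)\le e^{x^2/4}$ give
\begin{equation}\label{eq:subg}
\bE e^{\xi W}\le e^{\xi^2\Sigma/4},\qquad \bP(|W|\ge x)\le2e^{-x^2/\Sigma},\qquad \bE W^{2q}\le2\,q!\,\Sigma^q.
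\end{equation}

We measure the regularity of the $j$th block near $t$ by
\[
\Gamma_j(t)^2=1+\sum_{i\ge0}\frac1{i!}\int_\R\frac{|D_{j,i}(t+e^{-j}v)|^2}{(1+|v|)^{3/2}}\,\rd v,
\qquad
D_{j,i}(t)=\sum_{p\in\mathcal P_j}\Big(\frac{\log p}{\log X_j}\Big)^ip^{-1/2-\ii t}.
\]
The function $\Gamma_j^2$ is a polynomial with $\|\Gamma_j^2\|\ll X_j$. By \eqref{eq:subg} and Minkowski's inequality, $\bE\Gamma_j^{2q}\le(Cq)^q$. Comparing weights shows that
\begin{equation}\label{eq:slow}
\Gamma_j(t+v)\le2\Gamma_j(t)\qquad\text{for }|v|\le e^{-j}.
\end{equation}
Since $D_{j,i}'=-\ii(\log X_j)D_{j,i+1}$, Sobolev's inequality on an interval of length $e^{-j}$ gives
\begin{equation}\label{eq:D}
|D_{j,i}(t+v)|\ll\sqrt{(i+1)!}\;\Gamma_j(t)(1+e^j|v|)^{3/4}.
\end{equation}
The cases $i=0,1$ imply, for all real $v$,
\begin{equation}\label{eq:reg}
|Y_j(t)|\ll\Gamma_j(t),\qquad |Y_j(t+v)-Y_j(t)|\ll\Gamma_j(t)\min\{e^j|v|,(e^j|v|)^{3/4}\}.
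\end{equation}

Let $\kappa(t)$ be the largest $k\in[0,n-r_0]$ such that $\Gamma_j(t)\le\Delta_j^3$ for all $1\le j\le k$, and put
\[
Z(t)=|\zeta(\tfrac12+\ii t)|\,e^{-S_{\kappa(t)}(t)}.
\]
The polynomial $U_j=(\Gamma_j/\Delta_j^3)^{2\Delta_j^5}$ satisfies
\begin{equation}\label{eq:U}
U_j\ge\1\{\Gamma_j>\Delta_j^3\},\qquad \bE U_j\le(C/\Delta_j)^{\Delta_j^5},\qquad \log\|U_j\|\ll Le^{-\Delta_j/3}.
\end{equation}
In particular $\P(\Gamma_j(\tau+h)>\Delta_j^3/4)\ll e^{-\Delta_j^5}$. By \eqref{eq:slow} and a union bound over $e^{O(N)}$ points, the event
\[
\mathcal G=\big\{\Gamma_j(\tau+h)\le\Delta_j^3/2\ \text{ for all }|h|\le2H\text{ and }1\le j\le k_0+\tfrac23(n-k_0)\big\}
\]
has probability $1-o(1)$.

The small primes account for $\cE_H$. For each fixed integer $r\ge0$,
\begin{equation}\label{eq:small}
\E\max_{|h|\le2H}|S_{k_0+r}(\tau+h)-\log\cE_H|\ll_r1.
\end{equation}
This is trivial if $H\ge1$. If $H<1$, then \eqref{eq:mv} shows that $S_{k_0+r}(\tau)-\log\cE_H$ and $HS'_{k_0+r}(\tau+h)$ have second moments $O_r(1)$, and \eqref{eq:small} follows.

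Partition $[-\Delta_j^4,\Delta_j^4)$ into intervals of length $d_j^{-2}$, called \emph{cells of level $j$}. A \emph{box} is a product of cells of consecutive levels. Since $\sum_jd_j^{-2}<4$, each partial sum of coordinates varies by less than $4$ on a box. Every box $Q$ has $\gamma(Q)\ge\exp(-n^{10})$, so errors of size $T^{-c}$ are negligible in the estimates for boxes below. Put $\rho_j(v)=\sum_{p\in\mathcal P_j}\cos(v\log p)/p$.

\begin{lemma}\label{lem:cell}
For each cell $I$ of level $j$, there are real polynomials $P_I^\pm$ in the primes of $\mathcal P_j$ such that $P_I^-\le\1\{Y_j\in I\}\le P_I^+$, $\log\|P_I^\pm\|\ll Le^{-\Delta_j/3}$, and the following hold.
\begin{enumerate}
\item[(i)] For $|\alpha|\le4/L$,
\[
\bE P_I^+\le(1+O(d_j^{-2}))\gamma(I),\qquad \bE[e^{4Y_j^\alpha}P_I^+]\le(1+O(d_j^{-2}))e^{4\inf I}\gamma(I).
\]
\item[(ii)] Let $d_j\ge r_0$ and $1\le V\le d_j^2$, and let $I,I'\subset[-V,V]$ be cells of level $j$. Then $\bE P_I^-\ge(1-O(d_j^{-2}))\gamma(I)$. If $V^2|\rho_j(v)|\le\frac12$, then
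\[
\bE[P_I^+(t)P_{I'}^+(t+v)]\le\big(1+O(d_j^{-2}+V^2|\rho_j(v)|)\big)\gamma(I)\gamma(I').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_j$, $\eta=e^{-\Delta/10}$, $\Omega=e^{\Delta/5}$, $\delta=\exp(-e^{\Delta/20})$ and $J=2\lceil e^{\Delta/2}\rceil$. Let $I^s$ be $I$ lengthened by $s$ at each end, or shortened if $s<0$. With $\phi$ from Lemma~\ref{lem:phi}, let $g^\pm$ be the convolution of $\1_{I^{\pm\eta}}$ with $\Omega\phi(\Omega\,\cdot)$. This kernel has mass at most $\delta$ outside $[-\eta,\eta]$. By Bernstein's inequality, the $i$th derivative of $g^\pm$ is bounded by $\Omega^i$.

Let $E=\delta+(\Omega Y_j)^J/J!$. Define $P_I^\pm$ by evaluating at $Y_j$ the Taylor polynomial of degree $J-1$ of $g^\pm$ at $0$, and adding $\pm E$. Then
\[
\1_{I^{-2\eta}}(Y_j)-2E\le P_I^-\le\1_I(Y_j)\le P_I^+\le\1_{I^{2\eta}}(Y_j)+2E,
\]
and $\log\|P_I^\pm\|\ll J(\Delta+e^j)\ll Le^{-\Delta/3}$. By \eqref{eq:subg}, $\bE E^2\ll\delta^2$. Since $\gamma(I)\gg\Delta^{-2}e^{-\Delta^8}$, errors $O(\delta)$ are negligible. Moreover $\gamma(I^{\pm2\eta})=(1+O(\Delta^4\eta))\gamma(I)$. The first part of (i) thus reduces to
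\begin{equation}\label{eq:cell}
\bP(Y_j\in I^{2\eta})\le(1+O(d_j^{-2}))\gamma(I).
\end{equation}

For bounded $j$ this holds because $Y_j$ is bounded. Let $j$ be large. By \eqref{eq:pnt}, the Gaussian law with the variance of $Y_j$ has density at most $1+O(e^{-j/10})$ times that of $\gamma$. The Berry--Esseen theorem compares $Y_j$ with this law, with error $O(X_{j-1}^{-1/2})$. This proves \eqref{eq:cell} if $I$ meets $[-e^{j/5},e^{j/5}]$. Otherwise, let $x\ge e^{j/5}-1$ be the distance from $0$ to $I^{2\eta}$. By \eqref{eq:pnt} and \eqref{eq:subg}, the probability is at most $2\exp(-x^2(1+ce^{-j/10}))$. This is less than $\gamma(I)$, because $\gamma(I)\gg j^{-2}e^{-(x+2)^2}$.

Next, \eqref{eq:subg} applies to $Y_j^\alpha-Y_j$ with $\Sigma\ll e^{-2\Delta}$. Hence $\bP(|Y_j^\alpha-Y_j|>\eta)\le\delta^2$. As $\bE e^{8Y_j^\alpha}\ll1$, the Cauchy--Schwarz inequality gives
\[
\bE[e^{4Y_j^\alpha}P_I^+]\le e^{4(\sup I+3\eta)}\,\bP(Y_j\in I^{2\eta})+O(\delta),
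\]
which completes (i).

For (ii), apply the Berry--Esseen theorem in dimensions one and two. Its error is negligible since $V\le j^2$. The covariance matrix of $(Y_j(t),Y_j(t+v))$ has diagonal entries $\frac12+O(e^{-j/10})$ and off-diagonal entries $\frac12\rho_j(v)+O(X_{j-1}^{-1})$. On $[-V-1,V+1]^2$, the corresponding Gaussian density is that of $\gamma$ times $1+O(V^2e^{-j/10}+V^2|\rho_j(v)|)$. The same holds in dimension one without the last term.
\end{proof}

For a box $Q=\prod I_j$, put $P_Q=\prod P^+_{I_j}$. Since $r_0$ is large, $\|P_Q\|\le T^{1/1000}$.

\begin{lemma}\label{lem:fourth}
Let $2\le X\le T$, and let $F\ge0$ be a short polynomial in the primes $p\le X$. Then
\[
\frac1T\int_{T/2}^{3T}|\zeta(\tfrac12+\ii t)|^4F(t)\,\rd t\ll\Big(\frac L{\log X}\Big)^4\max_{|\alpha|\le4/L}\bE\Big[F\prod_{p\le X}|1-p^{-1/2-\alpha-\ii t}|^{-4}\Big]+T^{-1/10}.
\]
\end{lemma}

\begin{proof}
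For complex shifts $\alpha_1,\dots,\alpha_4\ll1/L$, put
\[
\mathcal F_\alpha(t)=\zeta(\tfrac12+\ii t+\alpha_1)\zeta(\tfrac12+\ii t+\alpha_2)\zeta(\tfrac12-\ii t+\alpha_3)\zeta(\tfrac12-\ii t+\alpha_4).
\]
Let $\mathcal F^X_\alpha$ be the same expression with each $\zeta$ replaced by its Euler product over $p\le X$. Let $\Phi$ be a fixed smooth function supported in $[1,2]$. Let $\mu,\nu\le T^{1/50}$ be coprime, with no prime factor above $X$. By Theorem~1.1 of \citet{BBLR}, the integral $\int\mathcal F_\alpha(t)(\mu/\nu)^{-\ii t}\Phi(t/T)\,\rd t$ equals $O(T^{4/5})$ plus six terms of the form
\[
\frac{\prod_{i\in\{1,2\},\,k\in\{3,4\}}\zeta(1+\alpha_i'+\alpha_k')}{\zeta(2+\alpha_1'+\dots+\alpha_4')}\cdot
\frac{\bE[\mathcal F^X_{\alpha'}(t)(\mu/\nu)^{-\ii t}]}{\bE\mathcal F^X_{\alpha'}}
\int\Big(\frac t{2\pi}\Big)^{-z}\Phi\Big(\frac tT\Big)\rd t.
\]
Here $\alpha'$ is a signed permutation of $\alpha$, $z\ll1/L$, and neither depends on $\mu,\nu$. (Expanding prime by prime shows that the quotient of expectations is $(\mu\nu)^{-1/2}$ times the two finite products denoted by $B$ in that theorem.)

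Sum this formula against the coefficients of $F$, and take $|\alpha_i|=i/L$. The quotient of zeta values is then $O(L^4)$. The local factor of $\bE\mathcal F^X_{\alpha'}$ at $p$ is $1+4/p+O(p^{-2}+(\log p)/(pL))$, and is bounded away from zero. So $|\bE\mathcal F^X_{\alpha'}|\asymp\log^4X$. H\"older's inequality bounds $|\bE[\mathcal F^X_{\alpha'}F]|$ by the maximum in the statement. The integral is holomorphic in the shifts, so the resulting bound also holds at $\alpha=0$. Finally, cover $[T/2,3T]$ by boundedly many dilates of a non-negative $\Phi$.
\end{proof}

\begin{proposition}\label{prop:dom}
Let $0\le k\le n-r_0$ and $|h|\le T/2$. Let $Q=I_1\times\dots\times I_k$ be a box, and write $Y=(Y_1,\dots,Y_k)$. With all functions evaluated at $\tau+h$,
\begin{equation}\label{eq:dom}
\P(Y\in Q)\ll\gamma(Q),\qquad \E\big[(1+Z)^b\,\1\{\kappa=k,\,Y\in Q\}\big]\ll e^{-\Delta_k^4}\gamma(Q).
\end{equation}
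\end{proposition}

\begin{proof}
The first bound follows from \eqref{eq:mv} applied to $P_Q$, Lemma~\ref{lem:cell}(i), and the independence of the blocks under $\bP$. Using $P_QU_{k+1}$ in place of $P_Q$ gives
\[
\P(\kappa=k,\,Y\in Q)\ll e^{-(\Delta_k-1)^5}\gamma(Q).
\]
(For $k=n-r_0$ this is just the first bound.) By H\"older's inequality, it remains to show, for some fixed $b'>b$, that
\begin{equation}\label{eq:bprime}
\E\big[Z^{b'}\1\{\kappa=k,\,Y\in Q\}\big]\ll e^{C\Delta_k^3}\gamma(Q).
\end{equation}
In the unconditional case take $b'=4$. On the event, $Z^4\le|\zeta|^4\exp(-4\sum_j\inf I_j)$. So \eqref{eq:bprime} follows from Lemma~\ref{lem:fourth} with $F=P_Q$ and $X=X_k$, together with Lemma~\ref{lem:cell}(i).

On RH take $b'=b+1$. We follow \citet{Ha13}. Let $\omega(y)=(1-y)e^{-y}$. The main Proposition of \citet{So} gives, for $t\asymp T$ and $2\le x\le T$,
\[
\log|\zeta(\tfrac12+\ii t)|\le\Re\sum_{p^i\le x}\frac{\omega(\log p^i/\log x)}{i\,p^{i(1/2+\ii t)}}+O\Big(\frac L{\log x}\Big).
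\]
Take $x=X_l$ with $k\le l\le n-r_0$. The terms with $i\ge2$ contribute $\Re\sum_{p\le x}\frac12p^{-1-2\ii t}+O(1)$. Let $R_{j,l}$ be the contribution of the terms with $i=1$ and $p\in\mathcal P_j$. Expanding $\omega$ in its Taylor series and using \eqref{eq:D}, we get $|R_{j,l}-\Re D_{j,0}|\ll e^{j-l}\Gamma_j$ and $|R_{j,l}|\ll\Gamma_j$. Hence, when $\kappa=k$,
\[
\log Z\le\sum_{k<j\le l}R_{j,l}+C\Delta_k^3+Ce^{\Delta_l}.
\]
Apply this with the largest $l$ such that $\Gamma_j\le e^{3\Delta_j/4}$ for all $k<j\le l$. Let $T_j$ be the Taylor polynomial of the exponential of degree $\lceil Ce^{3\Delta_j/4}\rceil$. For these $j$ we have $e^{b'R_{j,l}}\le4T_j(b'R_{j,l}/2)^2$. Therefore $Z^{b'}\le e^{C\Delta_k^3}F$, where
\[
F=\sum_{l=k}^{n-r_0}\exp(Ce^{\Delta_l})\,F_l\prod_{k<j\le l}4T_j(b'R_{j,l}/2)^2,\qquad
F_l=\big(\Gamma_{l+1}e^{-3\Delta_{l+1}/4}\big)^{2\lfloor c_1e^{\Delta_l}\rfloor},
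\]
except that $F_{n-r_0}=1$. Here $c_1$ is a small absolute constant.

For $l<n-r_0$, the scalar factor in $F_l$ absorbs $\exp(Ce^{\Delta_l})$. So $FP_Q$ is short if $c_1$ is small and $r_0$ is large. For these $l$ we also have $\bE F_l\le\exp(-c\Delta_le^{\Delta_l})$, and each factor of the product has bounded mean by \eqref{eq:subg}. Thus $\bE F\ll e^{C\Delta_k}$. Since $F$ involves only primes above $X_k$, applying \eqref{eq:mv} to $FP_Q$ proves \eqref{eq:bprime}.
\end{proof}

If $\kappa=k$, then $Y$ lies in some box, by \eqref{eq:reg}. Summing \eqref{eq:dom} over $Q$ and $k$ gives, for $|h|\le T/2$ and $0<\beta\le b$,
\begin{equation}\label{eq:global}
\E Z(\tau+h)\ll1,\qquad \E|\zeta(\tfrac12+\ii\tau)|^\beta\ll\sum_ke^{-\Delta_k^4}e^{\beta^2k/4}\ll L^{\beta^2/4}.
\end{equation}

\subsection{A maximal inequality}

In place of a discretization, we use the maximal function
\[
\zeta^*(t)=\sup_{v\in\R}|\zeta(\tfrac12+\ii t+\ii v)|\,e^{-|Lv|^{1/2}}.
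\]

\begin{proposition}\label{prop:sample}
With probability $1-o(1)$, we have for all $|h|\le H$ and $1/A\le\beta\le3A$,
\[
\zeta^*(\tau+h)^\beta\ll L\int_{|v|\le H/2}|\zeta(\tfrac12+\ii(\tau+h+v))|^\beta e^{-\beta|Lv|^{1/2}}\rd v+e^{\beta S_{k_0}(\tau)}.
\]
\end{proposition}

\begin{proof}
Let $D(t)=\sum_{\mu\le T}\mu^{-1/2-\ii t}$. Then $\zeta(\frac12+\ii t)=D(t)+O(T^{-1/2})$ on $[T/2,3T]$ \citep[Theorem~4.11]{Ti}. The Fourier transform of $\mathcal K(x)=\phi(x)\sin(2x)/(\pi\phi(0)x)$ equals $1$ on $[-1,1]$. Hence $D(t)=L\int D(t+v)\mathcal K(Lv)\,\rd v$. By the decay of $\phi$, the bounded function $g(v)=|D(\tau+h+v)|e^{-|Lv|^{1/2}}$ satisfies
\[
g(v')\ll L\int_\R g(v)e^{-|L(v-v')|^{1/2}}\rd v\qquad(v'\in\R).
\]
Split the integral at $|v|=H/2$. On the inner part, use H\"older's inequality if $\beta\ge1$, and $g\le\|g\|_\infty^{1-\beta}g^\beta$ if $\beta<1$. In both cases we obtain
\[
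\|g\|_\infty^\beta\ll L\int_{|v|\le H/2}g^\beta+\mathcal T^\beta,\qquad
\mathcal T=L\int_\R|D(\tau+v)|\exp\big(-\tfrac13\sqrt{L(H+|v|)}\big)\rd v.
\]
Also $\zeta^*(\tau+h)\le\|g\|_\infty+O(T^{-1/2})$, since the range $|v|>T/4$ is negligible. On $\mathcal G$ we have $|S_{k_0}(\tau)|\ll n^4$, so errors $O(T^{-1/2})$ are harmless. It remains to show that $\mathcal T\ll e^{S_{k_0}(\tau)}$ with probability $1-o(1)$.

Assume $\mathcal G$, and let $t=\tau+v$ with $|v|\le T/2$. Let $i$ be the largest integer in $[0,k_0]$ such that $i=0$ or $e^i|v|\le1$. Then $\Delta_i\le\log(L(H+|v|))+1$, and $\kappa(t)\ge i$ by \eqref{eq:slow}. By \eqref{eq:reg}, each of $S_{\kappa(t)}(t)-S_i(t)$, $S_i(t)-S_i(\tau)$ and $S_i(\tau)-S_{k_0}(\tau)$ is $O(\Delta_i^4)$. Hence
\[
|\zeta(\tfrac12+\ii t)|\le Z(t)\,e^{S_{k_0}(\tau)}\exp\big(C\log^4(L(H+|v|))\big).
\]
By \eqref{eq:global}, $\E[\1_{\mathcal G}\mathcal Te^{-S_{k_0}(\tau)}]\ll\int_{LH}^\infty\exp(C\log^4x-\sqrt x/3)\,\rd x+o(1)=o(1)$.
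\end{proof}

\subsection{Proofs of the upper bounds}\label{sec:up}

By Lemma~\ref{lem:Psi}, we may change $N$ by a bounded amount, keep $a$, and recompute $m,\lambda,M,\Pi$. In this subsection we take $N=n-r_0-k_0$ and $W_l=S_{k_0+l}-S_{k_0}$. We also write $W_l$ for the corresponding sum of coordinates under $\gamma$. For $0\le l\le N$, define
\begin{equation}\label{eq:barrier}
u=(m-1)N,\qquad B_l=u+l-\lambda l/N,\qquad \bar l=l\wedge(N-l),\qquad f_l=\bar l^{\,1/4}.
\end{equation}
Thus $B_l$ increases from $u$ to $M$, and $a=2u+u^2/N\asymp u$.

\begin{proposition}\label{prop:barrier}
Let $z$ be large and fixed. With probability $1-O(e^{-z})-o(1)$,
\[
W_l(\tau+h)\le B_l+f_l+z\qquad\text{for all }|h|\le2H\text{ and }1\le l\le\kappa(\tau+h)-k_0.
\]
\end{proposition}

\begin{proof}
Write $k=k_0+l$, so that $He^k\asymp e^{a+l}$.

\emph{The case $l\le N/2$.} We may apply \eqref{eq:subg} to $W_l$ with $\Sigma=l+C$, and to $e^{-k}W_l'$ with a bounded parameter. Write $V=B_l+f_l+z=\Sigma+u+g$. Since $\lambda l/N\le1+\log l$, we have $g\ge(f_l+z)/2$. Since $\Sigma\le2N/3$,
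\[
\frac{V^2}\Sigma\ge a+l+2g+\frac{(u+g)^2}{3\Sigma}.
\]
Let $q=\lceil V^2/\Sigma\rceil$. Then $q\ll l+(u+g)^2/\Sigma\ll_zN^2$. As $\Delta_k\ge N/2$, the $2q$th powers of $W_l$ and $e^{-k}W_l'$ are short. The maximum of $W_l^{2q}$ over $|h|\le2H$ is at most its average plus $2q\int|W_l|^{2q-1}|W_l'|$. By H\"older's inequality, its expectation is $\ll qe^{a+l}q!\,\Sigma^q$. Markov's inequality and Stirling's formula now give
\[
\P\Big(\max_{|h|\le2H}W_l(\tau+h)>V\Big)\ll q^{3/2}e^{a+l-V^2/\Sigma}\ll l^{3/2}e^{-f_l-z}.
\]
These bounds sum to $O(e^{-z})$.

\emph{The case $l>N/2$.} Suppose that, at some $h$, the inequality first fails at $l$. Let $|h'-h|\le e^{-k}\Delta_k^{-4}$. By \eqref{eq:reg}, $\sum_{j\le k}|Y_j(\tau+h')-Y_j(\tau+h)|\le1$. So $(Y_j(\tau+h'))_{j\le k}$ lies in a box contained in
\[
\mathcal U=\{W_i\le B_i+f_i+z+5\text{ for }i<l,\ \ W_l\ge V\},\qquad V=B_l+f_l+z-5.
\]
Apply Markov's inequality to the measure of the set of such $h'$. By \eqref{eq:dom}, our supposition has probability $\ll e^{a+l}\Delta_k^4\gamma(\mathcal U)$.

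Condition on $W_l=s\ge V$. We have $f_i\le f_l+(i\wedge(l-i))^{1/4}$. So Lemma~\ref{lem:ballot}(a) applies, with the line from $u+f_l+z+5$ to $s+10$. It gives
\[
\gamma(\mathcal U)\ll(1+a)(f_l+z)N^{-3/2}e^{-V^2/l}=(f_l+z)e^{-2m\lambda-V^2/l}.
\]
Write $V=l+u+g$, where now $g\ge f_l+z-5-\lambda$. Then
\[
V^2/l\ge l+2(u+g)+(u+g)^2/N\ge l+a+2mg.
\]
The probability is therefore $\ll\Delta_k^4(f_l+z)e^{-2(f_l+z)}$. Since $\Delta_k=\bar l+r_0$, these bounds also sum to $O(e^{-z})$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:max}]
First let $1/A\le\beta\le b$. Let $\mathcal B(h)$ be the event that, at $\tau+h$, we have $l:=\kappa-k_0\ge N/2$ and $W_i\le B_i+f_i+z$ for all $i\le l$. By $\mathcal G$ and Proposition~\ref{prop:barrier}, with probability $1-O(e^{-z})-o(1)$ it holds for all $|h|\le2H$.

We have $|\zeta|e^{-S_{k_0}}=Ze^{W_l}$. Summing \eqref{eq:dom} over boxes gives
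\[
\E\big[|\zeta|^\beta e^{-\beta S_{k_0}}\1_{\mathcal B(h)}\big]\ll\sum_{N/2\le l\le N}e^{-(N-l)^4}\int e^{\beta W_l}\,\1\{W_i\le B_i+f_i+z+4\text{ for }i\le l\}\,\rd\gamma.
\]
Put $z'=f_l+z+4$ and condition on $W_l=x+z'$, where $x\le B_l\le M$. The range $x<0$ contributes at most $e^{\beta z'}$ to the integral. For $x\ge0$, the density of $W_l$ is $\ll N^{-1/2}e^{-x^2/N}$. By Lemma~\ref{lem:ballot}(a) with the line $B_i+z'$, the conditional probability of the constraint is
\[
\ll z'\min\{1,(1+a)(1+M-x)/N\}.
\]
So the integral is $\ll e^{Cz'}(1+\sum_{y\ge0}e^{\beta(M-y)}\Pi(y))$. By Lemma~\ref{lem:Psi}, the sum over $l$ is $\ll_z\Psi_\beta(H)/H$. Now integrate over $|h|\le2H$, take $z$ large, and use Markov's inequality and \eqref{eq:small}. With probability at least $1-\e/3$,
\begin{equation}\label{eq:upb}
\cZ_\beta(2H)\ll_\e\cE_H^\beta\Psi_\beta(H).
\end{equation}
This proves \eqref{eq:mainup} if $\beta\le b$, and in particular if $\beta\le4-1/A$ or RH holds.

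Next suppose that $H\le L^{3-1/A}$ or that RH holds. Then $b-2m\gg1$, so $\Psi_\beta(H)\asymp L^{-1}e^{\beta M}$ for $b\le\beta\le3A$. Apply Proposition~\ref{prop:sample} and \eqref{eq:upb} with exponent $b$, together with \eqref{eq:small}. With probability at least $1-\e$, both \eqref{eq:upb} for $b$ and
\[
\max_{|h|\le H}|\zeta(\tfrac12+\ii\tau+\ii h)|\ll_\e\cE_He^M
\]
hold. This is the upper bound in Theorem~\ref{thm:max}. For $\beta>b$, the inequality $\cZ_\beta(H)\le\cZ_b(H)\max|\zeta|^{\beta-b}$ now gives \eqref{eq:mainup}.

Finally, let $L^{A^2}<H\le T$. Then $\cE_H=1$ and $\Psi_\beta(H)=HL^{\beta^2/4}$, and the hypotheses force $\beta\le b$. Summing \eqref{eq:global} over dyadic ranges gives $\E\cZ_\beta(H)\le(2H/T)\int_0^{3T}|\zeta(\frac12+\ii t)|^\beta\rd t\ll\Psi_\beta(H)$. Markov's inequality finishes the proof.
\end{proof}

\section{Lower bounds}

Nothing in this section assumes RH. Let $r\ge r_0$ be a large integer, and let $HL$ be large in terms of $r$.

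\subsection{Reduction to the Euler product}

\begin{proposition}\label{prop:euler}
If $t\in[T/2,3T]$ and $\kappa(t)\ge n-r$, then $\zeta^*(t)\gg_re^{S_{n-r}(t)}$.
\end{proposition}

\begin{proof}
Let $X=X_{n-r}$ and $F(s)=\zeta(s)\prod_{p\le X}(1-p^{-s})$. We claim that
\begin{equation}\label{eq:one}
\log X\int_\R F(\tfrac12+\ii t+\ii v)\,\phi(v\log X)\,\rd v=1+o(1).
\end{equation}
Move the contour to $\mathrm{Im}\,v=-1$. By Lemma~\ref{lem:phi}, the pole of $\zeta$ contributes $O(Xe^{-t^{4/5}})$. On the new line, $F(s)$ is the absolutely convergent sum of $\mu^{-s}$ over the integers $\mu$ with no prime factor $p\le X$. After moving the contour back, the term $\mu$ contributes $\mu^{-1/2-\ii t}\hat\phi(\log\mu/\log X)$. This is $1$ for $\mu=1$ and $0$ for $\mu>X$, which proves \eqref{eq:one}.

By \eqref{eq:reg}, for every real $v$,
\[
|S_{n-r}(t+v)-S_{n-r}(t)|\ll\sum_{j\le n-r}\Delta_j^3(e^j|v|)^{3/4}\ll|Lv|^{3/4}.
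\]
Taking absolute values in \eqref{eq:one}, we get
\[
1\ll\zeta^*(t)e^{-S_{n-r}(t)}\int_\R\exp\big(|Lv|^{1/2}+C|Lv|^{3/4}-|v\log X|^{4/5}\big)\log X\,\rd v.
\]
The integral is $O_r(1)$, since $\log X\asymp_rL$.
\end{proof}

\subsection{The measure of each level set}

From now on, take $k_1=k_0+r$, $N=n-r-k_1$ and $W_l=S_{k_1+l}-S_{k_1}$. Define $m,\lambda,M,\Pi$ and \eqref{eq:barrier} with this $N$. Let $y\ge0$ be an integer such that $x:=M-y\ge N/(3A)$. Constants in this subsection depend on neither $r$ nor $y$.

Apply Lemma~\ref{lem:ballot}(b) with the line $B_l$ and endpoints $s\in[x-1,x]$. Let $\cA$ be the union of the boxes of levels $k_1+1,\dots,k_1+N$ that meet the resulting set of paths. Then $\gamma(\cA)\gg\Pi(y)$. On $\cA$ we have, for some constant $K\ge1$,
\begin{equation}\label{eq:A}
|W_N-x|\le5,\qquad W_l\le B_l-f_l+5,\qquad |W_l-W_{l-1}|\le K(1+\bar l\,)\qquad(1\le l\le N).
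\end{equation}
Since $d_{k_1+l}\ge r+\bar l$, Lemma~\ref{lem:cell}(ii) applies at level $k_1+l$ with $V=K(1+\bar l\,)$. Let $\cA_l$ be the projection of $\cA$ on its last $N-l$ coordinates, with $\gamma(\cA_N)=1$.

\begin{lemma}\label{lem:proj}
For $1\le l\le N$, we have $\gamma(\cA_l)\ll\Pi(y)\min\{e^{a+l-cf_l},e^{Cl^2}\}$.
\end{lemma}

\begin{proof}
For $l>N/2$, the second bound holds because $\Pi(y)\ge e^{-CN}$. For $l=N$, the first bound is part of Lemma~\ref{lem:Psi}. So let $R=N-l\ge1$.

For a point of $\cA$, put $w=\lfloor B_l+5-W_l\rfloor\ge f_l-1$. The walk $W_{l+i}-W_l$ stays below the line $B_{l+i}-B_l+w+1$. It ends at $s=x-B_l+w+O(1)$, at distance $y+O(1)$ from that line. By Lemma~\ref{lem:ballot}(a),
\begin{equation}\label{eq:proj}
\gamma(\cA_l)\ll\sum_wR^{-1/2}\min\Big\{1,\frac{(1+w)(1+y)}R\Big\}\max_se^{-s^2/R},
\end{equation}
where $w$ and $s$ run over the values that occur. If $l\le N/2$, then $W_l\ll l^2$ by \eqref{eq:A}. Thus $w=u+O(l^2)$, $s=x+O(l^2)$ and $s^2/R\ge x^2/N-O(l^2)$. This proves the second bound.

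For the first bound, put $\chi=1\wedge(x/N)\ge1/(3A)$ and use $-s^2/R\le\chi^2R-2\chi s$. This gives
\[
\frac{x^2}N-\frac{s^2}R-a-l\le\frac{(x-\chi N)^2}N+(2\chi u-a)-\Big((1-\chi)^2l+\frac{2\chi\lambda l}N\Big)-2\chi w+O(1).
\]
On the right, the first term is at most $(u-\lambda)^2/N$ and the second is at most $-u^2/N$. The large bracket is at least $2\lambda l/N-\lambda^2/N$. Since $u/N=m-1$, we obtain
\[
\frac{x^2}N-\frac{s^2}R\le a+l-2\chi w-2m\lambda+\frac{2\lambda R}N+O(1).
\]
The remaining factors in \eqref{eq:proj}, divided by those in \eqref{eq:Pi}, are at most
\[
(N/R)^{1/2}\max\Big\{1,\frac{(1+w)N}{(1+a)R}\Big\}.
\]
If $l\le N/2$, this is $O(1+w)$, and $2\lambda R/N\le2m\lambda$. If $l>N/2$, it is $O((1+w)e^{2m\lambda})$, and $e^{2\lambda R/N}\ll R^{3/2}$. In both cases
\[
\gamma(\cA_l)\ll\Pi(y)\,e^{a+l}\,\bar l^{\,3/2}\sum_{w\ge f_l-1}(1+w)e^{-2\chi w}\ll\Pi(y)e^{a+l-cf_l}.\qedhere
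\]
\end{proof}

\begin{lemma}\label{lem:rho}
Let $1\le l\le N$, $j=k_1+l$ and $E_l=\{|v|\le H:|\rho_j(v)|>(r+\bar l\,)^{-4}\}$. Then
\[
\Leb(E_l)\ll H(r+\bar l\,)^8\big(e^{-a-r-l}+\exp(-e^{(r+l)/3})\big).
\]
\end{lemma}

\begin{proof}
Suppose that $H\le\exp(e^{j/3})$. The prime number theorem and partial summation give $\rho_j(v)\ll(e^j|v|)^{-1}+\exp(-ce^{j/2})$ for $|v|\le H$. As $r+\bar l\le j$, every $v\in E_l$ satisfies $|v|\ll(r+\bar l\,)^4e^{-j}$. This suffices, because $e^{-j}\asymp He^{-a-r-l}$.

If $H>\exp(e^{j/3})$, the Montgomery--Vaughan mean value theorem gives
\[
\int_{-H}^H\rho_j(v)^2\,\rd v\ll\sum_{p\in\mathcal P_j}\frac{H+p}{p^2}\ll H\exp(-e^{j/3}),
\]
and Chebyshev's inequality concludes.
\end{proof}

Let $\mathcal N_y$ be the measure of the set of $|h|\le H/2$ such that $Y(h):=(Y_j(\tau+h))_{k_1<j\le n-r}$ lies in $\cA$ and $\Gamma_j(\tau+h)\le\Delta_j^3$ for all $k_1<j\le n-r$.

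\begin{proposition}\label{prop:level}
We have $\P(\mathcal N_y<cH\Pi(y))\ll1/r$.
\end{proposition}

\begin{proof}
Let $Q=\prod I_j$ be a box of $\cA$. By \eqref{eq:U} and telescoping,
\[
\prod_j\1\{Y_j\in I_j,\ \Gamma_j\le\Delta_j^3\}\ge P_Q-\sum_j(P_{I_j}^+-P_{I_j}^-+U_j)\prod_{i\ne j}P_{I_i}^+.
\]
The right side is short. By Lemma~\ref{lem:cell} and \eqref{eq:U}, its mean is at least $(1-O(\sum_jd_j^{-2}))\gamma(Q)$, and the sum over these levels is $O(1/r)$. Hence
\begin{equation}\label{eq:first}
\E\mathcal N_y\ge(1-O(1/r))H\gamma(\cA).
\end{equation}

Given $h,h'$, let $l$ be the largest index with $h'-h\in E_l$, or $l=0$ if there is none. Drop the conditions on the first $l$ coordinates of $Y(h')$, and majorize the remaining conditions box by box. Use Lemma~\ref{lem:cell}(i) at the first $l$ levels and Lemma~\ref{lem:cell}(ii) at the others. This gives
\[
\P(Y(h)\in\cA,\ Y(h')\in\cA)\le(1+O(1/r))\gamma(\cA)\gamma(\cA_l).
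\]
Therefore
\[
\E\mathcal N_y^2\le(1+O(1/r))H^2\gamma(\cA)^2+O\Big(H\gamma(\cA)\sum_{l=1}^N\Leb(E_l)\gamma(\cA_l)\Big).
\]
Pair each of the two terms in Lemma~\ref{lem:rho} with the corresponding bound in Lemma~\ref{lem:proj}. The last sum is then
\[
\ll H\Pi(y)\sum_{l=1}^N(r+\bar l\,)^8\big(e^{-r-cf_l}+\exp(Cl^2-e^{(r+l)/3})\big)\ll\frac{H\gamma(\cA)}r.
\]
With \eqref{eq:first}, this yields $\E(\mathcal N_y-H\gamma(\cA))^2\ll H^2\gamma(\cA)^2/r$. Now apply Chebyshev's inequality.
\end{proof}

\subsection{Proofs of the lower bounds}\label{sec:low}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:max}]
Give each integer $y\in[0,M-N/(3A)]$ the weight $e^{\beta(M-y)}\Pi(y)$. By Proposition~\ref{prop:level}, the levels with $\mathcal N_y<cH\Pi(y)$ carry on average a fraction $O(1/r)$ of the total weight. With probability $1-O(1/r)$ they carry less than half of it, and then Lemma~\ref{lem:Psi} gives
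\[
\sum_ye^{\beta(M-y)}\mathcal N_y\gg_r\Psi_\beta(H).
\]
By \eqref{eq:small}, with probability $1-O(1/r)$ both $S_{k_0}(\tau)$ and $S_{k_1}(\tau+h)$ equal $\log\cE_H+O_r(1)$, for all $|h|\le H$. Assume these events, the event $\mathcal G$, and the event of Proposition~\ref{prop:sample}.

A point $h$ counted by $\mathcal N_y$ has $\kappa(\tau+h)\ge n-r$. By Proposition~\ref{prop:euler} and \eqref{eq:A},
\begin{equation}\label{eq:star}
\zeta^*(\tau+h)\gg_r\cE_He^{M-y}.
\end{equation}
Each $h$ is counted for at most $11$ values of $y$. Integrating Proposition~\ref{prop:sample} over $|h|\le H/2$ thus gives
\[
\cE_H^\beta\Psi_\beta(H)\ll_r\int_{|h|\le H/2}\zeta^*(\tau+h)^\beta\,\rd h\ll_r\cZ_\beta(H)+H\cE_H^\beta.
\]
The last term can be dropped, since $\Psi_\beta(H)/H\to\infty$. Taking $r$ large in terms of $\e$ proves \eqref{eq:mainlow}.

For the maximum, $\mathcal N_0>0$ with probability $1-O(1/r)$. Then \eqref{eq:star} and Proposition~\ref{prop:sample} give $\cE_He^M\ll_r\max_{|h|\le H}|\zeta(\frac12+\ii\tau+\ii h)|+\cE_H$, which suffices.

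Finally, let $H_0:=L^{A^2}<H\le T$. Inside $[-H,H]$, choose $\gg H/H_0$ disjoint intervals of length $2H_0$ with centers in $[0,T]$. Apply the case just proved at the heights $T$ and $2T$. Each interval contributes $\gg_\e H_0L^{\beta^2/4}$, except with probability $\e/2$. By Markov's inequality, with probability at least $1-\e$ half of the intervals do so. Then $\cZ_\beta(H)\gg_\e HL^{\beta^2/4}=\Psi_\beta(H)$.
\end{proof}

\appendix
\section{Useful estimates}

The following kernel is classical; see \citet{In}. We use the convention $\hat\phi(\xi)=\int\phi(x)e^{-\ii\xi x}\rd x$.

\begin{lemma}\label{lem:phi}
There is an even entire function $\phi$, non-negative on $\R$, such that $\phi(0)>0$, $\hat\phi(0)=1$, $\hat\phi$ is supported in $[-1,1]$, and $|\phi(z)|\ll\exp(|\mathrm{Im}\,z|-|z|^{4/5})$.
\end{lemma}

\begin{proof}
Normalize $\prod_{i\ge1}(\sin(a_iz)/(a_iz))^2$, where $a_i=ci^{-10/9}$ and $\sum a_i=\frac12$. The $i$th factor is bounded by $e^{2a_i|\mathrm{Im}\,z|}\min\{1,|a_iz|^{-2}\}$. For large $|z|$, there are $\gg|z|^{9/10}$ indices with $|a_iz|\ge e$. The support of $\hat\phi$ is given by the Paley--Wiener theorem.
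\end{proof}

Ballot estimates of the next type go back to \citet{Br}. We include a proof because we need uniformity in both endpoints.

\begin{lemma}\label{lem:ballot}
Let $(W_l)_{0\le l\le R}$ be a walk from $0$ with $\mathcal N(0,\frac12)$ steps, conditioned on $W_R=s$. Let $\psi$ be affine, with $p=\psi(0)\ge0$ and $q=\psi(R)-s\ge0$. Put $\bar l=l\wedge(R-l)$ and $\mathfrak p=\min\{1,(1+p)(1+q)/R\}$. Then, with absolute constants:
\begin{enumerate}
\item[(a)] the probability that $W_l\le\psi(l)+\bar l^{\,1/4}$ for all $l$ is $\ll\mathfrak p$;
\item[(b)] the probability that $W_l\le\psi(l)+1-\bar l^{\,1/4}$ and $|W_l-ls/R|\le C\bar l$ for all $l$ is $\gg\mathfrak p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W_l=ls/R-\mathfrak b(l)$, where $\mathfrak b$ is a Brownian bridge on $[0,R]$ with variance $\frac12$ per unit time. Let $\mu$ be the affine function from $p+1$ to $q+1$. Let $f$ interpolate $\bar l^{\,1/4}$ linearly. Let $A_z$ be the event that $\mu+\mathfrak b+zf\ge0$ on $[0,R]$. By reflection,
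\[
\Pr(A_0)=1-e^{-4(p+1)(q+1)/R}\asymp\mathfrak p.
\]

Let $0<l<R$ and $\sigma^2=\mathrm{Var}\,\mathfrak b(l)\le\bar l$. Given $\mu(l)+\mathfrak b(l)=w>0$, the probability of $A_0$ is
\[
G(w)=(1-e^{-4(p+1)w/l})(1-e^{-4(q+1)w/(R-l)}).
\]
Here $G$ increases and $G(w)/w^2$ decreases. Hence $\Pr(A_0)\gg G(\mu(l)+\sigma)$ and $G(\mu(l)+\sigma\xi)\le(1+\xi^2)G(\mu(l)+\sigma)$. It follows that,
\begin{equation}\label{eq:cond}
\text{given $A_0$, the density of }\mathfrak b(l)/\sigma\text{ is }\ll(1+\xi^2)e^{-\xi^2/2}.
\end{equation}

By the Cameron--Martin formula, $\Pr(A_z)/\Pr(A_0)$ is the conditional expectation, given $A_0$, of $\exp(2z\int f'\rd\mathfrak b-z^2\int f'^2)$. We have $\int f'^2\ll1$ and
\[
\int f'\,\rd\mathfrak b=\sum_{0<l<R}(2f(l)-f(l-1)-f(l+1))\,\mathfrak b(l).
\]
The coefficients are $O(\bar l^{\,-7/4})$, except for at most two central ones, which are $O(R^{-3/4})$. By \eqref{eq:cond}, this sum has bounded conditional mean. Jensen's inequality gives $\Pr(A_{-1})\ge\Pr(A_{-2})\gg\Pr(A_0)$. Gaussian measures are log-concave, so $\Pr(A_2)\Pr(A_{-2})\le\Pr(A_0)^2$. Thus $\Pr(A_2)\ll\Pr(A_0)$.

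On the event in (a), $\mu+\mathfrak b+2f\ge1+f$ at the integers. Given these values, $A_2$ has probability at least $\prod_l(1-e^{-4(1+f(l))})\gg1$. This proves (a). For (b), remove from $A_{-1}\subset A_0$ the events $|\mathfrak b(l)|>C\bar l$. By \eqref{eq:cond}, this costs $O(\mathfrak p\sum_{0<l<R}e^{-C^2\bar l/4})$, which is acceptable if $C$ is large.
\end{proof}

\begin{lemma}\label{lem:Psi}
Let $H\le L^{A^2}$ and $1/A\le\beta\le3A$, and let $HL$ be large in terms of $r$. Change $N$ by $O(r)$, keep $a$, and recompute $m,\lambda,M,\Pi$. Then $M$ changes by $O_r(1)$, and
\[
H\sum_{y\ge0}e^{\beta(M-y)}\Pi(y)\asymp_r\Psi_\beta(H).
\]
The same holds for the sum over the integers $0\le y\le M-N/(3A)$. Moreover, $\Psi_\beta(H)/H\to\infty$, and $e^{a+N}\Pi(y)\gg1$ for $0\le y\le M$.
\end{lemma}

\begin{proof}
Since $m^2N=a+N$ and $e^{2m\lambda}=N^{3/2}/(1+a)$, we have
\begin{equation}\label{eq:ident}
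e^{a+N}\Pi(y)=\min\{1+y,N/(1+a)\}\,e^{2my-(y+\lambda)^2/N}.
\end{equation}
This gives the last claim.

Let $\beta\ge2m$. The exponent $(\beta-2m)y+(y+\lambda)^2/N$ is at least $y/\ell-1$ for all $y\ge0$, and is $O(1)$ for $y\le\ell$. Also $1\ll\ell\le\sqrt N$. By \eqref{eq:ident}, the sum is $\asymp e^{\beta M-a-N}\ell\min\{\ell,N/(1+a)\}$, and the terms $y\le\ell$ give the lower bound.

Let $\beta\le2m$, and put $y_0=M-\beta N/2\ge-\lambda$. The sum equals
\[
e^{\beta^2N/4}\sum_{y\ge0}N^{-1/2}e^{-(y-y_0)^2/N}\min\{1,(1+a)(1+y)/N\}.
\]
Since $y_0+\sqrt N\asymp N/\ell$, this is $\asymp e^{\beta^2N/4}\min\{1,(1+a)/\ell\}$. The terms with $\sqrt N\le y-y_0\le2\sqrt N$ give the lower bound.

Changing $N$ by $O(r)$ changes $m$ by $O_r(1/N)$, $M$ by $O_r(1)$, and $\ell$ by a bounded factor. The two expressions in \eqref{eq:Psi} are comparable when $|\beta-2m|\le N^{-1/2}$. So $\Psi_\beta(H)$ changes by a factor $\asymp_r1$. Finally, the term with $M-y=(\beta\wedge1)N/2+O(1)$ is at least $e^{cN}$, so $\Psi_\beta(H)/H\to\infty$.
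\end{proof}

\end{document}
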